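# Worker and Firm Effects Models in the Presence of Feedback from Wages to Mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-period wage model of Abowd, Kramarz and Margolis when job moves may respond in an unrestricted way to past wage shocks. We ask when the variance of firm effects, and their covariance with worker effects, can be estimated. Least squares and its leave-out corrections are inconsistent even when all firms are large. We construct a difference-in-differences (DiD) estimator that links each worker's new employer to another worker's old employer, and we prove an accompanying lower bound for all estimators. In well-connected networks with $n$ workers, uniformly consistent estimation is possible if and only if the employment share of firms of bounded size vanishes. This remains true when the parameter involves only large firms. With firms of equal size, order $\log n$ workers per firm is necessary and sufficient for the rate $n^{-1/2}$. Above that threshold our estimator is asymptotically normal and correctly centered.

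**Keywords**: Matched employer–employee data, endogenous mobility, sequential exogeneity, variance components.

## 1. Introduction

Decompositions of wages into worker and firm effects, introduced by Abowd, Kramarz and Margolis (1999, AKM), are a standard tool in the study of inequality. They rest on exogenous mobility, which forbids a worker to change jobs because of a wage shock. Bonhomme (2025) singles out the removal of this restriction as an important direction in which little is known. In this paper, we determine when the firm and sorting components of the decomposition can be estimated without it.

To fix ideas, take the model

$$
\left\{
\begin{array}{lcl}
Y_{it}&=&\lambda_i+\psi_{M_{it}}+\eta_t+U_{it},\qquad t\in\{0,1\},\\[2pt]
M_{i1}&=&h(M_{i0},\lambda_i,U_{i0},\varepsilon_i),
\end{array}
\right. \tag{1.1}
$$

where $Y_{it}$ is the log wage of worker $i$ and $M_{it}$ is her employer. The worker effects $\lambda_i$, firm effects $\psi_j$, time effects $\eta_t$, shocks $(U_{it},\varepsilon_i)$ and function $h$ are unknown. Both the decision to leave and the destination may depend on $U_{i0}$. For example, a worker may quit after a poor year or be recruited after a good one.

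Our construction resembles an idea of Ban, Chen and Kédagni (2026). After differencing out individual effects, they cancel the contribution of an endogenous time-varying mediator by comparing different units at the same realized mediator values. They also use group membership as an instrument in the differenced equation, as we do with the baseline employer. Here the employer plays the role of the mediator. Their comparison conditions on a unit's whole mediator path, which feedback invalidates. We match the *end* of one worker's path to the *start* of another's.

Specifically, a worker who goes from firm $j$ to firm $k$ has a wage change that contains $\psi_k-\psi_j$. Add the wage change of a different worker who starts at $k$. Then $\psi_k$ cancels. The second worker was chosen by baseline employer alone, so his shocks have mean zero. Repeating this produces a *relay* of workers whose last employer is almost independent of the first. The contrast between two relays therefore reveals the gap between their starting firms.

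In a sample, a relay can run out of workers at a small firm. We show that this obstacle limits every method. Let firm $j$ have $n_j$ workers and employment share $s_j=n_j/n$. Over networks whose connectivity is bounded below, the smallest worst-case mean absolute error $R$ satisfies

$$
c\Big(n^{-1/2}+\sum_j s_je^{-Cn_j}\Big)\le R\le C\delta\log^3(3/\delta),
\qquad \delta=n^{-1/2}+\sum_j s_je^{-cn_j}.
$$

This holds for every size distribution without a dominant firm. The logarithmic factor disappears once all firms have $C\log n$ workers.

Our results connect to four lines of research. First, Andrews et al. (2008), Jochmans and Weidner (2019) and Kline, Saggio and Sølvsten (2020) study the noise in estimated firm effects under exogenous mobility. The last paper gives unbiased variance components that can be consistent with few movers per firm. Our lower bound shows that this has no general counterpart under feedback.

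Second, Abowd, McKinney and Schmutte (2019) and Bonhomme, Lamadon and Manresa (2019) allow endogenous mobility by reducing firms to finitely many types. Huang et al. (2026) characterize what AKM contrasts measure and give partial identification results. The preprint *AKM When Mobility May Be Endogenous* (arXiv:2612.39980) studies the bias of AKM in mover networks. We keep a separate effect and a separate feedback rule for each firm. We know of no earlier consistency result or lower bound in that setting with many firms.

Third, our population moment is of the type used by Anderson and Hsiao (1981) and Arellano and Bond (1991), and we claim no novelty for it. Chamberlain (2022) and Lee (2026) show that feedback obstructs the identification of heterogeneous coefficients. Mikusheva and Sølvsten (2025) treat many predetermined regressors in a time series with linear feedback.

Finally, several of our tools come from elsewhere. Solving linear equations by random walks goes back to von Neumann and Ulam (Forsythe and Leibler, 1950). Grünewälder and Obermayer (2011) use Rao–Blackwellization to estimate Markov value functions without bias. Estimating a polynomial expansion by U-statistics (Hoeffding, 1948) follows Robins et al. (2008) and Kong and Valiant (2018). The lower bound uses moment matching, as in Lepski, Nemirovski and Spokoiny (1999) and Wu and Yang (2019).

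Section 2 defines the parameters, and Section 3 treats identification. Section 4 develops the estimator, and Section 5 gives the lower bound and the thresholds. Section 6 contains two extensions, and Section 7 concludes.

## 2. Baseline framework

We observe $(Y_{i0},Y_{i1},M_{i0},M_{i1})$ for $n\ge3$ workers who follow (1.1), and we condition throughout on the baseline employers. Firm $j\in\{1,\dots,J\}$ has $n_j\ge1$ baseline workers. Write $\Delta Y_i=Y_{i1}-Y_{i0}$, $\Delta U_i=U_{i1}-U_{i0}$, $\eta=\eta_1-\eta_0$, and

$$
P_{jk}=\mathbb P(M_{i1}=k\mid M_{i0}=j),\quad g_j=\mathbb E[\Delta Y_i\mid M_{i0}=j],\quad \mu_j=\mathbb E[Y_{i0}\mid M_{i0}=j].
$$

Stayers are included in all three.

Fix a constant $B\ge1$ and a known probability vector $\omega$ with $\omega_j\le Bs_j$. Leading examples are employment weights on all firms or on a subset of them. For $x,y\in\mathbb R^J$, let $\operatorname{cov}_\omega(x,y)=\sum_j\omega_j(x_j-\omega'x)y_j$.

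**Definition 1.** With $\bar\lambda_j=\mathbb E[\lambda_i\mid M_{i0}=j]$, the firm and sorting components are

$$
\theta_V\equiv\operatorname{cov}_\omega(\psi,\psi),\qquad \theta_C\equiv\operatorname{cov}_\omega(\bar\lambda,\psi).
$$

A statement about $\theta$ applies to both components. Unless we say otherwise, $c$ and $C$ are positive constants that depend only on $B$ and may change between lines.

## 3. Identification: conventional estimands and relay DiD

### 3.1. Identifying assumptions

**Assumption 1** (Sequential exogeneity). $\mathbb E[U_{i0}\mid\lambda_i,M_{i0}]=0$ and $\mathbb E[U_{i1}\mid\lambda_i,M_{i0},Y_{i0},M_{i1}]=0$.

**Assumption 2** (Sampling and moments). The vectors $(\lambda_i,U_{i0},M_{i1},U_{i1})$ are independent across workers and identically distributed within each baseline firm. Moreover, $|\psi_j|\le B$ and $\mathbb E[Y_{it}^4\mid M_{i0},M_{i1}]\le B$.

Each firm may have its own distribution of workers, shocks and moves. Assumption 1 gives $\theta_C=\operatorname{cov}_\omega(\mu-\psi,\psi)$. The next lemma states the moment that we use and shows that the data may contain nothing more.

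**Lemma 1.**

*(i) Under Assumptions 1 and 2,*

$$
g=(P-I)\psi+\eta\mathbf 1. \tag{3.1}
$$

*(ii) Take any transition matrix $P$ and any $\psi$ with $\max_j|\psi_j|\le1/2$, and set $g=(P-I)\psi$. Some structure with this $(P,\psi)$ satisfies Assumptions 1 and 2 with $B=256$ and has the following observed distribution. For a worker who starts at $j$, $M_{i1}$ is independent of $(Y_{i0},Y_{i1})\in\{-4,4\}^2$, and*

$$
\mathbb E[Y_{i0}]=0,\qquad \mathbb E[Y_{i1}\mid Y_{i0}]=Y_{i0}/4+g_j .
$$

*In this structure, $\theta_C=-\theta_V$.*

*Proof.* See Appendix A.1.

### 3.2. Why least squares fails

The AKM estimator regresses $\Delta Y_i$ on a constant and the changes in the firm indicators. It thus conditions on $M_{i1}$, which is informative about $U_{i0}$.

**Claim 1.** *With two firms of equal size and $\omega=s$, the AKM estimator of $\theta_V$ can converge to $1/4$ when $\theta_V=0$.*

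*Proof.* Let $\psi=0$ and let the shocks be independent random signs. Set $M_{i1}=2$ exactly when $U_{i0}=-1$. The regressor $\mathbf 1\{M_{i1}=2\}-\mathbf 1\{M_{i0}=2\}$ has variance $1/2$ and covariance $1/2$ with $\Delta Y_i$. Hence the estimated gap between the firms converges to one. ∎

Leave-out corrections remove sampling noise. They vanish asymptotically in this example and leave the limit unchanged.

### 3.3. Identification of firm effects

Let $A=(I+P)/2$ and $\bar S^K=\frac12\sum_{r=0}^{K-1}A^rg$. Equation (3.1) reads $g/2=(A-I)\psi+\eta\mathbf 1/2$, so the sum telescopes:

$$
\bar S^K=A^K\psi-\psi+\tfrac12K\eta\mathbf 1. \tag{3.2}
$$

The contrast $\bar S^K_k-\bar S^K_j$ is a DiD estimand. It is free of worker effects and time effects.

**Proposition 1** (Identification). *Maintain Assumptions 1 and 2. If $P$ has exactly one closed communicating class, then*

$$
\psi_j-\psi_k=\lim_{K\to\infty}(\bar S^K_k-\bar S^K_j).
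$$

*Otherwise, there are two observationally equivalent structures with transition matrix $P$ whose firm effects differ by a nonconstant vector.*

*Proof.* See Appendix A.2.

Equation (3.1) is the Poisson equation of a Markov chain, and the first assertion is its usual solution. The difficulty is statistical. Row $j$ of $(P,g)$ is learned from only $n_j$ workers, and $\theta$ is a nonlinear function of all the rows.

## 4. Estimation with many small firms

### 4.1. The relay estimator

**Assumption 3** (Connectivity). $P$ has a stationary distribution $\pi$ with $B^{-1}\le\pi_j/s_j\le B$. For some $\gamma\in(0,1]$ and all $f\in\mathbb R^J$,

$$
\tfrac12\sum_{j,k}\pi_jP_{jk}(f_j-f_k)^2\ \ge\ \gamma\sum_j\pi_j(f_j-\pi'f)^2 .
$$

Firm sizes are thus within a constant factor of their steady-state values. The constant $\gamma$ is a spectral gap, similar to the connectivity measure in Jochmans and Weidner (2019). It is small when moves are rare or the market is segmented. The assumption concerns expected flows, which may be asymmetric and concentrated on a few destinations.

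**Definition 2.** A *relay* of length $K$ starts at a given firm and repeats the following step $K$ times. Toss a fair coin. On heads, do nothing. On tails, pick uniformly an unused worker whose baseline employer is the current firm, record her $\Delta Y_i$, and make $M_{i1}$ the current firm. The *total* of the relay is the sum of the recorded values.

A *draw* has three stages, and it never uses a worker twice.

1. Sample firms $j$ and $k$ independently from $\omega$.
2. Pick uniformly a worker who starts at $j$, and let $Y_*$ be her baseline wage.
3. Run relays from $j$, $j$ and $k$, with totals $S_1$, $S_2$ and $S_3$.

The draw *fails* if a firm is asked for a worker and has none left. In that case set $H_V=H_C=0$. Otherwise set

$$
H_V=S_1(S_2-S_3),\qquad H_C=-(Y_*+S_1)(S_2-S_3).
$$

Our estimator is the average over draws, $\hat\theta=\mathbb E[H\mid\text{data}]$. Replacing it by the mean of $N$ simulated draws costs $O(NK)$ operations and adds variance at most $CK^4/N$. Let $q_K$ be the probability of failure.

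**Proposition 2** (Risk bound for arbitrary firm sizes). *Under Assumptions 1–3, for every $K\ge1$,*

$$
\mathbb E|\hat\theta-\theta|\le C\big(e^{-\gamma K/4}+K^3n^{-1/2}+K^2q_K\big). \tag{4.1}
$$

*Let $\delta=n^{-1/2}+\sum_js_je^{-\gamma n_j/64}$ and $K=\lceil(4/\gamma)\log(3/\delta)\rceil$. Then*

$$
\mathbb E|\hat\theta-\theta|\le C\gamma^{-3}\delta\log^3(3/\delta). \tag{4.2}
$$

*Proof.* See Appendix A.4.

### 4.2. Inference

For $x\in\mathbb R^J$, define

$$
v_k(x)=\tfrac12\sum_{a\ge0}\sum_j\omega_j(x_j-\omega'x)(A^a)_{jk}.
$$

For a worker who starts at $j$, let

$$
\varphi_{V,i}=-\frac{2v_j(\psi)\Delta U_i}{s_j},\qquad
\varphi_{C,i}=\frac{\omega_j(\psi_j-\omega'\psi)(Y_{i0}-\mu_j)-v_j(\mu-2\psi)\Delta U_i}{s_j}.
$$

These are the influence functions obtained by solving the sample version of (3.1) with a fixed number of large firms. The relay estimator attains them with firms of logarithmic size.

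**Proposition 3** (Asymptotic normality). *Maintain Assumptions 1–3, and let $K=\lceil(4/\gamma)\log n\rceil$. There is a constant $C_0$, depending only on $B$, such that if $m\equiv\min_jn_j\ge C_0\gamma^{-3}\log n$, then*

$$
\mathbb E\Big(\hat\theta-\theta-\frac1n\sum_i\varphi_i\Big)^2\le\frac{C}{\gamma^4nm},
\qquad \Omega_n\equiv\frac1n\sum_i\mathbb E\varphi_i^2\le\frac C{\gamma^2}.
$$

*If in addition $\gamma$ is fixed and $\Omega_n$ is bounded away from zero, then $\sqrt{n/\Omega_n}\,(\hat\theta-\theta)\to_d N(0,1)$ as $n\to\infty$.*

*Proof.* See Appendix A.5.

**Remark 1** (Confidence intervals). Fix $G\ge2$, and form $G$ disjoint subsamples with $\lfloor n_j/G\rfloor$ workers from each firm. Each subsample satisfies the assumptions with $2B$ in place of $B$, so Proposition 3 applies after enlarging $C_0$. The $G$ estimates are independent, identically distributed and asymptotically normal. Their $t$-statistic therefore converges to $t_{G-1}$, as in Ibragimov and Müller (2010).

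## 5. Lower bounds and firm size thresholds

Fix the sizes $(n_j)$ and the weights $\omega$. Define

$$
R=\inf_{\tilde\theta}\ \sup\ \mathbb E|\tilde\theta-\theta| ,
$$

where the infimum is over all estimators and the supremum is over all structures satisfying Assumptions 1–3 with the given $(B,\gamma)$.

**Proposition 4** (Lower bound). *Suppose that $B\ge256$, $\gamma\le1/8$, and that $s_j\le1/32$ and $\omega_j\le2s_j$ for all $j$. There is an absolute constant $c>0$ such that:*

*(i) $R\ge c\big(n^{-1/2}+\sum_js_j64^{-n_j}\big)$;*

*(ii) if every firm has size $m$ and $\gamma m\le c\log n$, then $R\ge cn^{-1/4}$.*

*Proof.* See Appendix A.6.

**Remark 2** (Small firms cannot be discarded). The sum in (i) includes firms with $\omega_j=0$. Suppose that sixteen equal firms employ half of the workers, that $\omega$ is uniform on them, and that all other firms have some fixed size. In the networks used in the proof, order $n$ workers move directly between any two large firms. Under exogenous mobility, those moves and the stayers would estimate $\theta$ at rate $n^{-1/2}$. Under feedback, no estimator is uniformly consistent. The selection among direct movers can be recovered only by following their coworkers, some of whom join small firms.

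Combining the upper and lower bounds gives our main conclusion.

**Proposition 5** (Thresholds). *Let $n\to\infty$ with $B$ fixed, under the conditions of Proposition 4.*

*(i) For fixed $\gamma$, $R\to0$ if and only if $\sum_{j:\,n_j\le m}s_j\to0$ for every fixed $m$.*

*(ii) For fixed $\gamma$ and a common firm size $m$, $R\asymp n^{-1/2}$ if $m\ge C_0\gamma^{-3}\log n$, whereas $R\ge cn^{-1/4}$ if $m\le c\gamma^{-1}\log n$.*

*(iii) For $\gamma=n^{-o(1)}$ and a common firm size $m$, $R=n^{-1/2+o(1)}$ if $\gamma m\ge32\log n$, whereas $R\ge cn^{-1/4}$ if $\gamma m\le c\log n$.*

*Proof.* For any fixed $a>0$, the condition in (i) is equivalent to $\sum_js_je^{-an_j}\to0$. Parts (i) and (iii) then follow from Propositions 2 and 4. Part (ii) follows from Propositions 3 and 4. ∎

Since $\theta$ is bounded, $R\to0$ is equivalent to the existence of a uniformly consistent estimator.

## 6. Extensions

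### 6.1. Projections on firm characteristics

For a known bounded characteristic $x$, the parameter $\operatorname{cov}_\omega(x,\psi)$ is estimated by taking $H=-x_j(S_2-S_3)$. Propositions 2 and 3 hold with the same proofs and with $\varphi_i=-v_j(x)\Delta U_i/s_j$.

### 6.2. Markets without stayers

Bounded firms are not an obstacle in every network. Suppose that $n_j\ge3$ and $P_{jk}\le Bs_k$ for all $j,k$, so that almost nobody stays at a small firm.

A draw involves at most $3K+2$ arrivals at firms, counting the two starting firms. Each arrival lands on firm $j$ with conditional probability at most $Bs_j$. Failure at $j$ requires at least two arrivals there and $n_j\le3K$. Hence

$$
q_K\le\sum_{j:\,n_j\le3K}\{(3K+2)Bs_j\}^2\le CK^3/n .
$$

For fixed $\gamma$, (4.1) then gives the rate $n^{-1/2}\log^3n$ with three workers per firm. Such a market cannot be created by deleting stayers, because deletion invalidates (3.1).

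## 7. Summary and discussion

We have determined when the firm and sorting components of the two-period AKM model can be estimated under unrestricted feedback. In well-connected networks, uniform consistency is possible exactly when firms of bounded size employ a vanishing share of workers. Logarithmic firm size already permits standard inference.

Some questions remain. Our general bounds differ by a logarithmic factor and by the constant in the exponent. The choice of $K$ uses a lower bound on $\gamma$. Assumption 2 excludes shocks shared by coworkers. Finally, the lower bound concerns two periods and mean restrictions. Longer panels or fully independent shocks supply further moments, and we have not determined how much they help.

## Appendix A. Proofs of main results

### A.1. Proof of Lemma 1

For (i), average $\Delta Y_i=\psi_{M_{i1}}-\psi_{M_{i0}}+\eta+\Delta U_i$ given $M_{i0}=j$.

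For (ii), set $\eta_0=\eta_1=0$, fix a baseline firm $j$, and drop the index $i$. Draw $M_1$ from row $j$ of $P$, and independently draw $Y_0$ uniformly from $\{-4,4\}$. Then draw $a\in\{-2,2\}$ and $Y_1\in\{-4,4\}$ with

$$
\mathbb E[a\mid Y_0,M_1]=Y_0/4-\psi_{M_1}+(P\psi)_j,\qquad
\mathbb E[Y_1\mid a,Y_0,M_1]=a+\psi_{M_1}-\psi_j .
$$

These means lie in $[-2,2]$ and $[-3,3]$, so the distributions exist. Put $\lambda=a-\psi_j$ and define the shocks by (1.1). The restriction on $U_1$ holds by construction.

Averaging over $M_1$ gives $\mathbb E[a\mid Y_0]=Y_0/4$. Thus $a$ has the sign of $Y_0$ with probability $3/4$, whichever sign that is. It follows that $\mathbb E[Y_0\mid a]=a$, which is the restriction on $U_0$.

Finally, $\mathbb E[Y_1\mid Y_0,M_1]=Y_0/4+g_j$, and this determines the conditional distribution of the binary variable $Y_1$. Since $\mu=0$, we have $\theta_C=-\theta_V$. ∎

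### A.2. Proof of Proposition 1

The matrix $A$ has a positive diagonal and the same closed classes as $P$. If there is one such class, $A^K$ converges to a matrix with identical rows. The formula then follows from (3.2).

If there are several, let $f_j$ be the probability that the chain started at $j$ eventually enters the first class. Then $Pf=f$, and $f$ is not constant. Both $\psi=0$ and $\psi=f/2$ give $g=0$. The corresponding structures in Lemma 1(ii) have the same observed distribution. ∎

### A.3. An auxiliary lemma

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and norm of $L^2(\pi)$. The adjoint $A^*$ is also a transition matrix. Put $\rho=(1-\gamma/2)^{1/2}$, so that $\rho\le e^{-\gamma/4}$ and $1-\rho\ge\gamma/4$.

**Lemma 2.** *Under Assumption 3, for all $a\ge0$ and all $j$:*

*(i) $\|Af\|\le\rho\|f\|$ and $\|A^*f\|\le\rho\|f\|$ whenever $\pi'f=0$;*

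*(ii) $\sum_k\{(A^a)_{jk}-\pi_k\}^2/\pi_k\le\rho^{2a}/\pi_j$, and in particular $(A^a)_{jj}\le\pi_j+\rho^a$;*

*(iii) $(\omega'A^a)_j\le B^3s_j$.*

*Proof.* The left side of the inequality in Assumption 3 equals $\langle f,(I-P)f\rangle$. Also $\|Pf\|\le\|f\|$ by Jensen's inequality. Hence, for $\pi'f=0$,

$$
\|Af\|^2\le\tfrac12\|f\|^2+\tfrac12\langle f,Pf\rangle\le(1-\gamma/2)\|f\|^2 .
$$

Both $A$ and $A^*$ preserve the mean-zero subspace, so they have the same norm on it. This proves (i). The sum in (ii) is $\|A^{*a}(e_j/\pi_j-\mathbf 1)\|^2$, where $e_j$ is the $j$th unit vector, so (ii) follows from (i). For (iii), use $\omega\le B^2\pi$, $\pi'A=\pi'$ and $\pi\le Bs$. ∎

### A.4. Proof of Proposition 2

*Step 1: bias.* Give each firm a queue consisting of its workers in random order, followed by infinitely many independent copies. Serve all requests from these queues, and call the resulting statistic $H^\circ$. We may take $H=H^\circ\mathbf 1\{\text{no copy is used}\}$.

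Each queue is an i.i.d. sequence. Given the starting firms, $Y_*$ and the three relays are therefore independent. Each relay is a Markov chain with matrix $A$, and its expected total is the relevant coordinate of $\bar S^K$. Thus

$$
\mathbb EH_V^\circ=\operatorname{cov}_\omega(\bar S^K,\bar S^K),\qquad
\mathbb EH_C^\circ=-\operatorname{cov}_\omega(\mu+\bar S^K,\bar S^K).
$$

By (3.2), Lemma 2(i) and $\omega\le B^2\pi$, we obtain $|\mathbb EH^\circ-\theta|\le C\rho^K$.

Now condition on the randomization and on both employers of every worker and copy. This determines who is used and whether the draw fails. Every wage still has fourth moment at most $B$, so the conditional second moment of $H^\circ$ is at most $CK^4$. Hence $|\mathbb EH-\mathbb EH^\circ|\le CK^2q_K$.

*Step 2: variance.* Let $H_1,H_2$ come from two draws that are independent given the data. Then $\operatorname{Var}(\hat\theta)=\operatorname{Cov}(H_1,H_2)$.

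Generate an independent copy of every worker. Form a new data set by replacing the workers used in the first draw with their copies. The first draw depends only on its randomization and on the workers it uses. The new data set is therefore independent of that draw and has the original distribution. Run the second draw on it with the same randomization, and call the result $H_3$. Then $H_3$ is an independent copy of $H_1$.

We have $H_2=H_3$ outside the event $F$ that the second draw selects a label used by the first. By symmetry within firms and Lemma 2(iii), a draw uses a given label at firm $j$ with probability at most $CKs_j/n_j=CK/n$. The first draw uses at most $3K+1$ labels, so $\mathbb P(F)\le CK^2/n$. Conditioning as in Step 1 gives

$$
\operatorname{Var}(\hat\theta)=\mathbb E[H_1(H_2-H_3)\mathbf 1_F]\le CK^4\,\mathbb P(F)\le CK^6/n .
$$

This proves (4.1).

*Step 3: failure.* Suppose first that $3BK^2\le n$. Failure at firm $j$ requires $n_j\le3K$, and then $K\pi_j\le1$. It also requires one of the three chains in Step 1 to begin more than $n_j/4$ of its steps at $j$.

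From any starting firm, the expected number of steps begun at $j$ is at most

$$
\sum_{a<K}(A^a)_{jj}\le1+4/\gamma\le5/\gamma .
$$

Let $L=\lceil10/\gamma\rceil\le11/\gamma$. By Markov's inequality and the strong Markov property, this number reaches $lL$ with probability at most $2^{-l}$ for each integer $l\ge0$. A chain started from $\omega$ begins at least one step at $j$ with probability at most $B^3Ks_j$. Therefore

$$
q_K\le CK\sum_js_j2^{-\lfloor n_j/(4L)\rfloor}\le CK\sum_js_je^{-\gamma n_j/64}.
$$

By (4.1), the risk is at most $C(e^{-\gamma K/4}+K^3\delta)$. If $3BK^2>n$, the same bound follows from the trivial bound $CK^2$. The stated choice of $K$ gives (4.2). ∎

### A.5. Proof of Proposition 3

*Step 1: a U-statistic representation.* For large $C_0$ we have $m\ge3K+1$, so no draw fails. Given the data, the starting firms and the coins, an admissible list containing $c_j$ workers from firm $j$ has probability $\prod_j(n_j-c_j)!/n_j!$. This does not depend on the order in which the relays are run. In each product that makes up $H$, a relay that does not appear may thus be run last and ignored.

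Order the workers of each firm at random. Cut the first $mb_j$ into $m$ batches of size $b_j=\lfloor n_j/m\rfloor$. Let *fold* $r$ consist of the $r$th batch of every firm. The folds are i.i.d., and batches at different firms are independent. Let $\hat P_r,\hat g_r,\hat\mu_r$ be the sample versions of $P,g,\mu$ in fold $r$, and put $\hat A_r=(I+\hat P_r)/2$.

Suppose step $r$ of a relay samples from fold $r$. Given the folds, its vector of expected totals is

$$
\hat S_1=\tfrac12\sum_{r=1}^K\hat A_1\cdots\hat A_{r-1}\hat g_r .
$$

Define $\hat S_2$ in the same way from folds $K+1,\dots,2K$. Let $\hat X=\hat S_1$ for $\theta_V$, and $\hat X=-(\hat\mu_{2K+1}+\hat S_1)$ for $\theta_C$.

Every request is served from a different fold. After averaging over the orderings, workers are therefore sampled uniformly without replacement. It follows that $\hat\theta=\mathbb E[\mathcal U\mid\text{data}]$, where $\mathcal U$ is the average of $\operatorname{cov}_\omega(\hat X,\hat S_2)$ over all permutations of the $m$ folds.

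*Step 2: three inequalities.* Write $\|\cdot\|_2$ for the root mean square of a random variable. For a random vector $V$, let $\|V\|_*=\max_j\|V_j-\pi'V\|_2$. Call $W$ a *noise of level $\kappa$* if its coordinates are centered and uncorrelated, with $\mathbb EW_k^2\le\kappa^2/b_k$. Let $D_r=\hat A_r-A$. For any such $W$:

(a) $\|A^aW\|_*\le C\rho^a\kappa$.

(b) If $V$ is independent of fold $r$, then $D_rV$ is a noise of level $\|V\|_*$.

(c) If $X$ is independent of $W$, then $\|\operatorname{cov}_\omega(X,A^aW)\|_2\le C(m/n)^{1/2}\rho^a\kappa\|X\|_*$.

To prove these, note that $1/b_k\le2Bm/(n\pi_k)$ and $n\pi_j\ge m/B$. Lemma 2(ii) gives

$$
\sum_k\{(A^a)_{jk}-\pi_k\}^2\,\mathbb EW_k^2\le\frac{2Bm\kappa^2\rho^{2a}}{n\pi_j}\le2B^2\kappa^2\rho^{2a},
$$

which is (a). Given $V$, the coordinates of $D_rV$ are independent and centered. The $k$th has variance at most $b_k^{-1}\sum_lP_{kl}(V_l-\pi'V)^2$, which gives (b).

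For (c), let $w_j=\omega_j(X_j-\omega'X)/\pi_j$. Then $\pi'w=0$ and $\mathbb E\|w\|^2\le B^2\|X\|_*^2$. The covariance equals $\langle A^{*a}w,W\rangle$. Its second moment given $X$ is at most $(2Bm/n)\kappa^2\|A^{*a}w\|^2$, and Lemma 2(i) applies.

*Step 3: higher-order terms.* Let $\xi_r$ be half the vector of batch means of $\Delta U_i$ in fold $r$. Since $\hat g_r/2=(\hat A_r-I)\psi+\eta\mathbf 1/2+\xi_r$, we have

$$
\hat S_1=\hat A_1\cdots\hat A_K\psi-\psi+\tfrac12K\eta\mathbf 1+\sum_{r=1}^K\hat A_1\cdots\hat A_{r-1}\xi_r .
$$

Substitute $\hat A_r=A+D_r$. Then $\hat S_1-\bar S^K$ is the sum, over nonempty sets $\{r_1<\dots<r_d\}\subseteq\{1,\dots,K\}$, of the terms

$$
A^{a_1}D_{r_1}A^{a_2}\cdots D_{r_{d-1}}A^{a_d}\big(\xi_{r_d}+D_{r_d}A^{K-r_d}\psi\big), \tag{A.1}
$$

where $a_l=r_l-r_{l-1}-1$ and $r_0=0$. Call $d$ the degree of the term. Each term has mean zero in each of its folds, given the others.

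The last factor in (A.1) is a noise of level $C$. Applying (a) and (b) in turn shows that (A.1) equals $A^{a_1}W$, where $W$ is a noise of level $C^d\rho^{a_2+\dots+a_d}$. Also, $\hat\mu_r-\mu$ is a noise of level $C$, and $\|\bar S^K\|_*+\|\mu\|_*\le C$.

Expand $\operatorname{cov}_\omega(\hat X,\hat S_2)$ bilinearly, noting that its two arguments are independent. Use (a) and (c), and sum each exponent with $\sum_a\rho^a\le4/\gamma$. The root mean squares of the terms of total degree $d\ge1$ then add up to at most $(m/n)^{1/2}(C/\gamma)^d$.

Copies of a term evaluated on different sets of $d$ folds are orthogonal. Averaging over permutations therefore multiplies its root mean square by at most $\binom md^{-1/2}\le(d/m)^{d/2}$. The terms of degree two or more contribute to $\mathcal U$ a root mean square of at most

$$
\Big(\frac mn\Big)^{1/2}\sum_{d=2}^{2K+1}\Big(\frac{Cd}{\gamma^2m}\Big)^{d/2}
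\le\Big(\frac mn\Big)^{1/2}\sum_{d\ge2}\frac{Cd}{\gamma^2m}\,2^{-(d-2)}
\le\frac{C}{\gamma^2\sqrt{nm}} .
$$

Here $C_0$ is chosen so that $C(2K+1)/(\gamma^2m)\le1/4$.

*Step 4: constant and linear terms.* Since $\rho^K\le1/n$, the constant term is within $C/n$ of $\theta$. Let bars on $\xi$ and $D$ denote averages over the $m$ folds. After averaging, the linear part of either $\hat S_1$ or $\hat S_2$ is

$$
\sum_{r=1}^KA^{r-1}\big(\bar\xi+\bar DA^{K-r}\psi\big).
$$

Averaging over folds divides noise levels by $\sqrt m$. Lemma 2(ii) and the Cauchy–Schwarz inequality give $\|A^a\psi\|_*\le C\rho^a(n/m)^{1/2}$. By (c), the terms involving $\bar D$ thus contribute at most

$$
CK\rho^Km^{-1/2}\le C/(\gamma\sqrt{nm}).
$$

The last bound also covers two further changes: replacing $\bar S^K$ by $-\psi$ inside the covariances, and extending the sum over $r$ to infinity.

Finally, $\sum_{a\ge0}\operatorname{cov}_\omega(x,A^a\bar\xi)=2v(x)'\bar\xi$. Taking the expectation given the data replaces each average over $mb_j$ workers by the average over all $n_j$. The linear term becomes $n^{-1}\sum_i\varphi_i$. Conditional expectation does not increase the mean square of the remainder, so the first bound is proved.

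*Step 5: normality.* For bounded $x$, define $w$ as in Step 2. Then $v_j(x)/\pi_j=\frac12\sum_a(A^{*a}w)_j$. This vector has norm at most $C/\gamma$, which bounds $\Omega_n$.

Moreover, $|(A^{*a}w)_j|\le C\min\{1,\rho^a\sqrt n\}$, so $|v_j(x)|/s_j\le C\gamma^{-1}\log n$. The $\varphi_i$ are independent and centered, and $n^{-2}\sum_i\mathbb E\varphi_i^4\to0$ for fixed $\gamma$. Lyapunov's theorem applies. Since $m\to\infty$, the remainder is $o_p(n^{-1/2})$. ∎

### A.6. Proof of Proposition 4

We use only the structures of Lemma 1(ii). Their observed distribution is determined by $(P,g)$, and $\theta_C=-\theta_V$. It suffices to treat $\theta_V$, and we may restrict estimators to $[0,1]$.

*Step 1: dividing the firms.* Pair firms of equal size, leaving at most one firm of each size unpaired. The unpaired firms contribute at most $1/n$ to $\sum_js_j64^{-n_j}$.

Let $m_\ell$ be the common size in pair $\ell$, and let $u_\ell=m_\ell/n$. Select pairs in increasing order of size for as long as $\sum u_\ell\le1/16$. Either all pairs are selected, or the selected ones have $\sum u_\ell\ge1/32$. The sum over all pairs is at most $1/2$. In both cases, summing over selected pairs,

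$$
\sum_\ell u_\ell64^{-m_\ell}\ge\frac1{32}\Big(\sum_js_j64^{-n_j}-\frac1n\Big). \tag{A.2}
$$

Call the selected firms *satellites*, and put one firm of each pair on the left and the other on the right. The remaining firms have $\omega$-weight at least $3/4$, and each has weight at most $1/16$. Split them into a left *core* and a right *core*, each with weight at least $1/4$. Each core then has employment share at least $1/8$. Let $\chi_j=1$ on the left and $\chi_j=-1$ on the right, so that $\operatorname{cov}_\omega(\chi,\chi)\ge3/4$.

*Step 2: the network.* Given numbers $p_\ell\in[1/2,1]$, define a transition matrix $Q$ as follows. To "enter a core" means to draw one of its firms in proportion to size.

- A core worker goes to satellite $\ell$ on her own side with probability $u_\ell$. She enters the opposite core with probability $1/4$. Otherwise she enters her own core.
- A worker at a satellite of pair $\ell$ enters the core on her own side with probability $p_\ell$. Otherwise she stays.

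A stationary distribution $\pi$ gives mass $z$ to each core, spread in proportion to size, and mass $zu_\ell/p_\ell$ to each satellite of pair $\ell$. Normalization gives $z\in[4/9,1/2]$. Hence $4/9\le\pi_j/s_j\le4$.

For $f\in\mathbb R^J$, let $\bar f_1$ and $\bar f_{-1}$ be its size-weighted means over the left and right cores. Every worker enters the core on her own side with probability at least $1/2$. By Jensen's inequality,

$$
\sum_{j,k}\pi_jQ_{jk}(f_j-f_k)^2\ge\tfrac12\sum_j\pi_j(f_j-\bar f_{\chi_j})^2+\tfrac29(\bar f_1-\bar f_{-1})^2 .
$$

The $\pi$-variance of $f$ is at most $2\sum_j\pi_j(f_j-\bar f_{\chi_j})^2+\frac12(\bar f_1-\bar f_{-1})^2$. So $Q$ has gap at least $1/8$. With $\nu=8\gamma\le1$, the matrix $P=(1-\nu)I+\nu Q$ satisfies Assumption 3.

*Step 3: two priors.* Fix integers $d_\ell\ge1$. Independently across pairs, draw $N_\ell\sim\operatorname{Binomial}(d_\ell,1/2)$, and set

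$$
p_\ell=\frac12+\frac{N_\ell}{2d_\ell},\qquad \sigma_\ell=(-1)^{N_\ell},\qquad x_\ell=\frac{\sigma_\ell}{16p_\ell},\qquad \tau=2\sum_\ell u_\ell x_\ell .
$$

Let $x(j)=x_\ell$ at both satellites of pair $\ell$, and $x(j)=0$ in the cores. The two priors use this random $P$ and the firm effects

$$
\psi_j^\pm=\chi_j\Big\{\frac18\pm\big(\tau+x(j)\big)\Big\},
$$

which satisfy $|\psi_j^\pm|\le1/2$. At a core firm,

$$
g_j=\nu\chi_j\Big\{\pm\sum_\ell u_\ell x_\ell-\frac12\Big(\frac18\pm\tau\Big)\Big\}=-\frac{\nu\chi_j}{16}.
$$

At a satellite of pair $\ell$, $g_j=\mp\nu\chi_j\sigma_\ell/16$.

*Step 4: the priors are hard to distinguish.* The data of core workers have one fixed distribution under every realization of either prior. The data of different pairs are independent under each prior.

Consider one pair and drop the index $\ell$. Let $\Pi_p$ be the distribution of the destinations of its $2m$ workers. By Lemma 1(ii), their wages are independent of their destinations given $(p,\sigma)$, with a distribution $\Gamma_{\pm\sigma}$ that does not involve $p$. The difference between the two marginal distributions is therefore

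$$
\mathbb E[\sigma\Pi_p]\otimes(\Gamma_1-\Gamma_{-1}).
$$

Up to sign, $\mathbb E[\sigma\Pi_p]$ is $2^{-d}$ times the $d$th finite difference of $p\mapsto\Pi_p$ with step $1/(2d)$. The measure $\Pi_p$ is a product of $2m$ factors. Each is affine in $p$, with a derivative of $L^1$ norm $2\nu$. The $d$th derivative of $\Pi_p$ thus vanishes if $d>2m$, and it always has $L^1$ norm at most $(4m\nu)^d$.

Consequently, the two distributions for the pair coincide if $d=2m+1$. For any $d$, their $L^1$ distance is at most $2(m\nu/d)^d$.

*Step 5: the priors separate the parameter.* The partial fraction identity $\sum_{i=0}^d(-1)^i\binom di/(d+i)=d!\,(d-1)!/(2d)!$ gives

$$
\mathbb E[\sigma/p]=2^{1-d}\binom{2d}{d}^{-1}\ge2\cdot8^{-d}.
$$

In particular, $\mathbb Ex_\ell>0$. Next,

$$
\theta_V(\psi^+)-\theta_V(\psi^-)=\frac12\Big\{\tau\operatorname{cov}_\omega(\chi,\chi)+\sum_j\omega_jx(j)(1-\chi_j\,\omega'\chi)\Big\}.
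$$

The last sum has nonnegative expectation. Hence the prior means of $\theta_V$ differ by at least

$$
\tfrac38\,\mathbb E\tau\ge\tfrac3{32}\sum_\ell u_\ell8^{-d_\ell}.
$$

Let $\Lambda$ be the $L^1$ distance between the two marginal distributions of the full data. The two means of any estimator differ by at most $\Lambda$. By the triangle inequality,

$$
2R\ge\frac3{32}\sum_\ell u_\ell8^{-d_\ell}-\Lambda. \tag{A.3}
$$

*Step 6: conclusion.* First use the network without satellites, and take $\psi=b\chi$ with $b=1/8$ or $b=(1+n^{-1/2})/8$. The two values of $\theta_V$ differ by at least $cn^{-1/2}$. The probabilities $\mathbb P(Y_{i1}=4\mid Y_{i0})$ lie in $[1/4,3/4]$ and differ by at most $1/(128\sqrt n)$. The total Kullback–Leibler divergence is thus below $1/2$, and Pinsker's inequality bounds the total variation distance by $1/2$. The sum of the two risks is at least the separation times one minus this distance. Hence $R\ge cn^{-1/2}$.

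For (i), take $d_\ell=2m_\ell+1$, so that $\Lambda=0$. Combine (A.2) and (A.3), and absorb the term $1/n$ using $R\ge cn^{-1/2}$.

For (ii), the selected pairs have $\sum u_\ell\ge1/32$. Take $d_\ell=d=\lceil(\log n)/9\rceil$, so that $8^{-d}\ge n^{-1/4}/8$. If $\gamma m\le e^{-18}(\log n)/72$, then $(m\nu/d)^d\le n^{-2}$, and therefore $\Lambda\le2/n$. The result follows from (A.3) and $R\ge cn^{-1/2}$. ∎
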